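\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Hypothesis}[Lemma]{Hypothesis}
\newtheorem{Definition}[Lemma]{Definition}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\E}{\mathbf E}
\newcommand{\LL}{\mathcal L}\newcommand{\GG}{\mathcal G}\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}\newcommand{\htop}{h_{\rm top}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}\ }

\begin{document}
\title{\bf Pesin's Formula per Unit Volume for Stochastic Ginzburg--Landau Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We study the randomly forced complex Ginzburg--Landau equation on $\R^d$. We construct the density of Lyapunov exponents of a space-time invariant measure, and show that the entropy per unit volume is at most the integral of the positive exponents against this density. For smooth homogeneous Gaussian forcing we prove equality. For the cubic equation in one and two dimensions, equality holds for all values of the parameters, every non-zero forcing of this kind, and every homogeneous stationary measure of the Markov process. When the nonlinearity is monotone we also obtain a variational principle and an explicit bound on the topological entropy, equal to $4/(3\pi)$ on the line. The proofs observe the solution through weak white noise, and use a determinant bound in place of invariant manifolds.
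\end{abstract}

\section{Introduction}

The entropy of a smooth dynamical system is at most the sum of its positive Lyapunov exponents \cite{Ru78}. For random systems with a smooth stationary measure the two are equal. This is Pesin's formula, in the version of Ledrappier and Young \cite{LY}. In an extended system both sides should be proportional to the volume \cite{Ru82}, and the corresponding identity between densities is commonly taken for granted in the physics literature \cite{LPT}.

For the Ginzburg--Landau equation on $\R^d$, the rigorous upper bounds on entropy have been much coarser. Collet and Eckmann \cite{CE} defined the topological entropy per unit volume and proved it finite. Rougemont \cite{R} added a random forcing, constructed invariant measures, and proved
\begin{equation}\label{old}
h_\mu\le\htop\le\gamma\,d_{\rm up}<\infty .
\end{equation}
Here $\gamma$ bounds the rate at which orbits separate, and $d_{\rm up}$ is a density of dimension. Zelik \cite{Ze} studied such quantities for general reaction-diffusion systems. Turaev and Zelik \cite{TZ} found a quintic equation with positive entropy, and Eckmann and Hairer \cite{EH} constructed invariant measures for homogeneous Gaussian forcing on the line.

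We replace the bound on $h_\mu$ in \eqref{old} by Ruelle's inequality per unit volume, and prove that for Gaussian forcing it is an equality. The bound on $\htop$ is replaced by a number depending only on $d$.

Section~\ref{model} describes the model and Section~\ref{summary} states the results. Section~\ref{bounds} contains estimates on solutions, Section~\ref{spectrum} constructs the Lyapunov spectrum, and Section~\ref{entropy} treats the entropies. Four longer proofs are deferred to Sections~\ref{pprop}--\ref{pvar}.

We close with the nearest earlier results. The entropy formula has been studied in Hilbert and Banach spaces under compactness assumptions that leave finitely many unstable directions \cite{LS,BY}. Per unit volume, it is known for weakly coupled lattices of uniformly hyperbolic maps \cite{Ji}. To our knowledge it has not been proved for a partial differential equation in infinite volume. Continuous Lyapunov distributions were constructed in \cite{BHL} for invertible cocycles in von Neumann algebras, and their link with determinants appears in \cite{De}. Our cocycle is not invertible, and we use subadditivity instead. Other borrowed ideas are credited where they occur.

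\section{Model and Definitions}\label{model}

The equation is
\begin{equation}\label{eq}
du=(\LL u-N(u))\,dt+dW,\qquad \LL=(1+i\alpha)\Delta+1,\quad N(u)=(1+i\beta)|u|^{2q}u,
\end{equation}
with $u_t(x)\in\mathbf C$ and $x\in\R^d$. We regard $\mathbf C$ as $\R^2$. Thus scalar products are real, and $DN(u)$ is a real $2\times2$ matrix. Let $Q=[0,1]^d$ and $Q_x=x+Q$ for $x\in\Z^d$. A random field is \emph{stationary} if its law is invariant under $\Z^{1+d}$. A random variable is \emph{moderate} if all its moments are finite.

We encode the forcing by a stationary solution $z$ of $dz=(\LL-2)z\,dt+dW$. We assume that $z,\nabla z,\nabla^2z$ are continuous and that $\sup_{0\le t\le1}\|z_t\|_{C^2(Q)}$ is moderate. This covers $W=0$ and the stationary forcings of \cite{R}. It also covers \emph{Gaussian forcing}, by which we mean $W=\sigma*\mathsf W$, with $\sigma$ a Schwartz function and $\mathsf W$ a cylindrical Wiener process on $L^2(\R^d;\mathbf C)$. We also write $\sigma$ for the convolution operator.

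\begin{Definition}
$\KK_z$ is the set of continuous functions $u$ on $\R^{1+d}$, of polynomial growth in $x$ locally uniformly in $t$, such that $w=u-z$ satisfies
\begin{equation}\label{weq}
\partial_tw=\LL w-N(u)+2z
\end{equation}
in the sense of distributions. An \emph{invariant measure} is the law $\mu$ of a stationary pair $(u,z)$ with $u\in\KK_z$ almost surely. For Gaussian forcing, $\mu$ is \emph{Markov} if, for each $t$, the increments of $W$ after time $t$ are independent of $(u_s,z_s)_{s\le t}$.
\end{Definition}

Markov measures are the trajectory laws of homogeneous stationary measures of the Markov process \eqref{eq}. The following is assumed throughout.

\begin{Hypothesis}\label{hyp}
We have $d\le3$, $q\ge\frac12$, and at least one of the following holds.
\begin{itemize}
\item[\rm(H1)] $|\beta|\le\sqrt{2q+1}/q$, and $q\le1$ if $d=3$.
\item[\rm(H2)] $dq\le2$, the forcing is Gaussian, and $\mu$ is Markov.
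\end{itemize}
\end{Hypothesis}

\head{Remark} (H1) contains the range of \cite{R}. It makes $N$ monotone, because
$\ip{DN(a)b,b}\ge(q+1-q\sqrt{1+\beta^2})|a|^{2q}|b|^2\ge0$. (H2) puts no condition on $\alpha$ or $\beta$.

\medskip
For a box $F\subset\Z^{1+d}$ let $u_F=(u_n|_{Q_x})_{(n,x)\in F}$. For a finite Borel partition $\Sigma$ of $C(Q)$, let $\Sigma^F$ list the elements of $\Sigma$ containing the components of $u_F$. Let $\mathcal N_z(F,\eps)$ be the least number of sets of diameter at most $\eps$, for the distance $\|u_F-v_F\|_\infty$, that cover $\KK_z$.

\begin{Definition}
The measure-theoretic entropy and, under {\rm(H1)}, the topological entropy are
$$h_\mu=\sup_\Sigma\lim_F\frac{H(\Sigma^F\mid z)}{|F|},\qquad
\htop=\lim_{\eps\to0}\lim_F\frac{\E\log\mathcal N_z(F,\eps)}{|F|}.$$
\end{Definition}

In $\lim_F$ all sides of $F$ tend to infinity. By subadditivity these limits are infima, so the sides may be taken in any order. These are the entropies of \cite{R}, written for complete trajectories. Conditioning on the future of the noise, as is done there, gives the same rate by martingale convergence.

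Let $A(t,s)$ be the propagator of $\partial_t\psi=\LL\psi-DN(u_t)\psi$ (see Lemma~\ref{Lprop}), and put $A_T=A(T,0)$. Let $1_x$ be multiplication by the indicator of $Q_x$. For a positive random operator $B$ on $L^2(\R^d)$, covariant under $\Z^d$, the trace per unit volume is
$$\tau(B)=\E\tr(1_0B1_0).$$
The \emph{Lyapunov distribution at time $T$} is the measure $\nu_T$ on $\R$ given by $\int f\,d\nu_T=\tau f(T^{-1}\log|A_T|)$, with $f(-\infty)=0$.

\head{Notations} We write $\ip x=(1+|x|^2)^{1/2}$ and $|f|_x=\|f\|_{L^2(Q_x)}$. For spatially stationary $f$ we put $\|f\|_m=(\E\int_Q|f|^m)^{1/m}$ and $[f]_m=(\E|f|_0^m)^{1/m}$. A \emph{copy of $(u,z)$ over a $\sigma$-field $\GG$} is a pair $(v,z^v)$ drawn from the conditional law of $(u,z)$ given $\GG$, conditionally independently of all other variables. It has law $\mu$. The joint law is invariant under the translations that preserve $\GG$. Constants may depend on the equation, on $\mu$, on a time horizon and on a moment $m$, but never on the small parameters $\eps,\delta,\rho$.

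\section{Summary of Results}\label{summary}

The first result is Ruelle's inequality per unit volume.

\head{Theorem A} {\it Let $\mu$ be an invariant measure. As $T\to\infty$ through the integers, $\nu_T$ converges vaguely to a measure $\nu_\mu$, and
$$h_\mu\le\Lambda_\mu:=\int\lambda^+\,\nu_\mu(d\lambda)=\lim_{T\to\infty}\frac1T\,\tau\log^+|A_T|<\infty .$$}

The main result is that Gaussian forcing turns this into an equality.

\head{Theorem B} {\it Let the forcing be Gaussian and let $\mu$ be Markov. Assume either that $q$ is an integer and $\sigma\ne0$, or that $\hat\sigma$ has no zeros. Then
$$h_\mu=\int\lambda^+\,\nu_\mu(d\lambda).$$
In particular, for the cubic equation on $\R$ or $\R^2$ the formula holds for all $\alpha,\beta$ and all $\sigma\neq0$.}

\medskip
No hyperbolicity, ergodicity or uniqueness of $\mu$ is assumed. For integer $q$, the noise may be arbitrarily weak and confined to an arbitrarily narrow band of frequencies.

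To prove Theorem B we observe $u$ with accuracy $\eps$, knowing the forcing with accuracy $\delta$. The entropy is the rate at which information is gained when first $\delta\to0$ and then $\eps\to0$. When $\eps$ and $\delta$ are comparable the problem linearises, and the rate is at least $\Lambda_\mu$. The main point is that the scales in between carry almost no information. They are governed by the small singular values of the linearised space-time operator. These are logarithmically integrable because the operator is triangular in time.

Finally, put $c_d=2(2\pi)^{-d}\int_{\R^d}(1-|k|^2)_+\,dk$. Thus $c_1=\frac4{3\pi}$, $c_2=\frac1{4\pi}$ and $c_3=\frac2{15\pi^2}$.

\head{Theorem C} {\it Under {\rm(H1)}, for every forcing, $\ \htop=\sup_\mu h_\mu\le\sup_\mu\Lambda_\mu\le c_d$.}

\head{Remark} For $W=0$ and $u=0$ one has $h_\mu=0$ and $\Lambda_\mu=c_d$. So $\sigma\ne0$ is necessary in Theorem B, and $c_d$ is the best bound on $\Lambda_\mu$. We do not claim that it is the best bound on $\htop$. Nor do we prove that $\Lambda_\mu>0$ for some Markov measure with $\sigma\ne0$. The measure $\nu_\mu$ is defined directly in infinite volume, and we do not compare it with the spectra of bounded systems. We add nothing on $d_{\rm up}$.

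\section{Bounds on Solutions}\label{bounds}

For $0<t\le T$ and $1\le m\le\infty$, the Gaussian kernel of $e^{t\LL}$ satisfies
\begin{equation}\label{heat}
\begin{split}
\|1_xe^{t\LL}1_y\|_{\HS}+\|1_xe^{t\LL}1_y\|_{L^2\to L^\infty}&\le Ct^{-d/4}e^{-|x-y|},\\
\|1_x\nabla^je^{t\LL}1_y\|_{L^m\to L^m}&\le Ct^{-j/2}e^{-|x-y|}.
\end{split}
\end{equation}
By Duhamel's formula, elements of $\KK_z$ have two continuous spatial derivatives of polynomial growth. By the Borel--Cantelli lemma, a stationary family of moderate variables is almost surely $O(\ip x)$.

\begin{Lemma}\label{Lprop}
Let $(u,z)$ and $(v,z^v)$ have law $\mu$ and be jointly stationary in space. Put $V=\int_0^1DN(v+s(u-v))\,ds$. The equation $\partial_t\psi=(\LL-V)\psi$ has a unique propagator on functions for which $|\psi|_x$ grows polynomially, and
$$\|1_xA(t,s)1_y\|\le\Gamma_x\,e^{-|x-y|},\qquad0\le s\le t\le T .$$
The family $\Gamma_x$ is stationary and moderate, with moments bounded independently of the joint law.
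\end{Lemma}

The proof is in Section~\ref{pprop}.

\begin{Proposition}\label{Preg}
The variable $\sup_{0\le t\le1}\|u_t\|_{C^2(Q)}$ is moderate. Under {\rm(H1)} it is bounded by a moderate function $R$ of $z$, simultaneously for all $u\in\KK_z$.
\end{Proposition}

\begin{proof}
Call a quantity \emph{controlled} if it is bounded by a moderate variable, which under (H1) is required to depend only on $z$. Products of controlled quantities, and exponentially weighted sums of their translates, are controlled.

We use weighted energy estimates as in \cite{GV,R}. Let $\phi=e^{-\ip x}$, $\|f\|_\phi^2=\int\phi|f|^2$ and
$$\Theta=1+\sup_{-2\le t\le1}\int\phi\,(|z|+|\nabla z|+|\nabla^2z|)^{2q+2}.$$
Since $\ip{N(w+z),w}\ge\frac34|w|^{2q+2}-C|z|^{2q+2}$, Eq.~\eqref{weq} gives
$$\frac d{dt}\|w\|_\phi^2+\|\nabla w\|_\phi^2+\int\phi|w|^{2q+2}\le C\Theta .$$
The last integral is at least $c\|w\|_\phi^{2q+2}$. Hence $\|w_t\|^2_\phi\le C\Theta$ on $[-1,1]$, whatever $w_{-2}$ is. The integrals over $[-1,1]$ of $\|\nabla w\|_\phi^2$ and $\int\phi|w|^{2q+2}$ are then controlled too.

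Next we control $\sup_{0\le t\le1}|\nabla w_t|_0$. Under (H1), monotonicity and an integration by parts give
$$-\int\phi\ip{\nabla N(u),\nabla w}\le\int\phi\ip{\nabla N(u),\nabla z}\le C\int\phi|u|^{2q+1}(|\nabla z|+|\Delta z|).$$
Thus $\frac d{dt}\|\nabla w\|_\phi^2\le C(\|\nabla w\|_\phi^2+\int\phi|w|^{2q+2}+\Theta)$. We integrate from $s$ to $t$ and average over $s\in[-1,0]$.

Under (H2), put $V=DN(u)$ and write
$$\nabla w_t=A(t,s)\nabla w_s+\int_s^tA(t,s')(2-V_{s'})\nabla z_{s'}\,ds'.$$
The Gagliardo--Nirenberg inequality gives $|V|_0\le C\|u\|_{H^1(Q)}^{p}|u|_0^{2q-p}$ with $p=d(q-\frac12)\le2$. So $\int_0^1|V_t|_0\,dt$ is controlled. We apply Lemma~\ref{Lprop} and again average over $s$.

In both cases $H^1(Q)\subset L^{4q+2}(Q)$, so $\sup_t|N(u_t)|_0$ is controlled. Duhamel's formula and \eqref{heat} now control $u$, $\nabla u$ and $\nabla^2u$ in $L^\infty(Q)$, in this order. For the last one, put one derivative on $N(u)$.
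\end{proof}

\head{Remark} Invariant measures exist by the usual averaging argument \cite{R,EH}. One starts from $u=0$ with the forcing cut off in space, removes the cutoff, and takes a limit point of space-time averages. The estimates above give tightness, and for Gaussian forcing the limit is Markov.

\begin{Lemma}\label{Llin}
In the setting of Lemma~\ref{Lprop}, put $r=u-v$ and $\zeta=z-z^v$. Suppose that $\|r_0\|_m+\sup_{0\le t\le T}\|\zeta_t\|_m\le C_m\eta$ for all $m$. Let $A$ be the propagator for $V=DN(v)$. Then
$$r_T=A_T(r_0-\zeta_0)+\zeta_T+\int_0^TA(T,s)(2-V_s)\zeta_s\,ds+\mathsf e,\qquad\|\mathsf e\|_2\le C\eta^2 .$$
\end{Lemma}

\begin{proof}
Let $\tilde V$ be the potential of Lemma~\ref{Lprop}. Then $y=r-\zeta$ solves $\partial_ty=(\LL-\tilde V)y+(2-\tilde V)\zeta$. That lemma, Proposition~\ref{Preg} and H\"older's inequality give $[r_t]_m+[\tilde V_tr_t]_m\le C_m\eta$ for all $m$. Duhamel's formula for $e^{t\LL}$ and \eqref{heat} improve this to $\|r_t\|_m\le C_m\eta$, since $d/4<1$.

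The remainder $g=N(u)-N(v)-Vr$ satisfies $|g|\le C(|u|+|v|)^{2q-1}|r|^2$, so $\|g_t\|_4\le C\eta^2$. Finally $\mathsf e=-\int_0^TA(T,s)g_s\,ds$.
\end{proof}

Taking $\eta=0$ and a copy over $(u_0,z)$ shows that $u_T$ is almost surely a function of $(u_0,z)$.

\section{The Lyapunov Spectrum}\label{spectrum}

The bounded covariant random operators form (after complexification) a von Neumann algebra $\mathfrak M$, on which $\tau$ is a faithful normal semifinite trace. Time translations preserve $\tau$. The space $L^2(\tau)$ consists of the covariant matrices $B_{xy}=1_xB1_y$ with $\|B\|_\tau^2=\sum_y\E\|B_{0y}\|_\HS^2<\infty$. Its elements are $\tau$-measurable operators, possibly unbounded.

Put $V=DN(u)$. Duhamel's formula $A(t,s)=e^{(t-s)\LL}-\int_s^tA(t,s')V_{s'}e^{(s'-s)\LL}ds'$, Lemma~\ref{Lprop} and \eqref{heat} give
\begin{equation}\label{HS}
(\E\|A(t,s)_{xy}\|_\HS^m)^{1/m}\le C(t-s)^{-d/4}e^{-|x-y|/2}.
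\end{equation}
Matrices whose blocks decay faster than any power in all these norms form a $*$-algebra inside $L^2(\tau)$. Its product is the product of $\tau$-measurable operators. To see this, discard the blocks with $|x-y|>n$ or $\|B_{xy}\|>n$, and let $n\to\infty$.

Let $s_t(B)$, $t>0$, be the generalised singular numbers of $B$. They satisfy $s_t(B)=s_t(B^*)$ and increase with $B^*B$. We use the following facts from \cite{FK} (see Theorem~4.2 there). If $f$ is continuous and increasing, $f(0)=0$, and $f(e^t)$ is convex, then
\begin{equation}\label{FK}
\tau f(|B|)=\int_0^\infty f(s_t(B))\,dt,\qquad\tau f(|BC|)\le\int_0^\infty f(s_t(B)s_t(C))\,dt .
\end{equation}
In particular $\tau\log^+|BC|\le\tau\log^+|B|+\tau\log^+|C|$. Define
$$\ell(B)=\tfrac12\tau\log(1+B^*B)\le\tfrac12\|B\|_\tau^2 .$$
From \eqref{FK} and $1+(1+a)b\le(1+a)(1+b)$ we get
\begin{equation}\label{ell}
\ell(CB)\le\ell(D)+\ell(B)\qquad\text{if }C^*C\le1+D^*D\ \text{ or }\ CC^*\le1+DD^* .
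\end{equation}
The same holds for rectangular matrices of operators.

\begin{Proposition}\label{Pspec}
The measure $\nu_\mu$ and the limit in Theorem A exist, and $T^{-1}\ell(cA_T)\to\Lambda_\mu<\infty$ for every $c>0$.
\end{Proposition}

\begin{proof}
Put $\Lambda_T(\lambda)=T^{-1}\tau\log^+(e^{-\lambda T}|A_T|)=\int(s-\lambda)_+\nu_T(ds)$. The sequence $T\Lambda_T(\lambda)$ is subadditive, and $\Lambda_T(\lambda)\le\Lambda_1(\lambda)\le e^{-2\lambda}\|A_1\|_\tau^2$. So the convex functions $\Lambda_T$ converge locally uniformly, and their second derivatives $\nu_T$ converge vaguely. The limit function vanishes at $+\infty$, hence equals $\int(s-\lambda)_+\nu_\mu(ds)$.

Since $\frac12\log(1+s^2)=\int\log^+(e^{-\lambda}s)\,(2\cosh^2\lambda)^{-1}d\lambda$, we have
$$\frac1T\ell(cA_T)=\int\Lambda_T\Bigl(\frac{\lambda-\log c}T\Bigr)\frac{d\lambda}{2\cosh^2\lambda}.$$
Dominated convergence concludes the proof.
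\end{proof}

The next bound is the volume contraction estimate of \cite{CFT}, taken per unit volume.

\begin{Proposition}\label{Pcd}
Under {\rm(H1)}, $\Lambda_\mu\le c_d$.
\end{Proposition}

\begin{proof}
The potential $V^M=V/\max(1,|V|/M)$ is bounded and accretive. Consider the time-ordered product of the factors $e^{\LL/n}\exp(-V^M_{j/n}/n)$, $0\le j<n$. Each factor has $\tau\log^+|\cdot|\le\tau\log^+|e^{\LL/n}|=c_d/n$. So the product has $\tau\log^+|\cdot|\le c_d$, and its norm is at most $e$.

Let $n\to\infty$ and then $M\to\infty$. The products converge strongly to $A_1$, together with their adjoints. This follows from Trotter's formula, and then from Duhamel's formula and Lemma~\ref{Lprop} applied to compactly supported data. Fatou's lemma gives $\Lambda_1(0)\le c_d$, and $\Lambda_\mu\le\Lambda_1(0)$.
\end{proof}

For Gaussian forcing, the Malliavin operator is
$$M_T=\int_0^TA(T,s)\sigma\sigma^*A(T,s)^*\,ds\in L^1(\tau)\cap L^2(\tau).$$

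\begin{Lemma}\label{Linj}
Under the assumptions of Theorem B, $M_1$ is injective.
\end{Lemma}

The proof is in Section~\ref{pinj}. No quantitative form of injectivity is needed.

\begin{Proposition}\label{Pcontrol}
If $M_1$ is injective, then $\liminf_TT^{-1}\ell(\rho M_T^{1/2})\ge\Lambda_\mu$ for every $\rho>0$.
\end{Proposition}

\begin{proof}
We use the regularised control of \cite{HM}. Choose $A'\in\mathfrak M$ close to $A_1$ in $L^2(\tau)$, and put $K=M_1^{1/2}(M_1+\eta)^{-1}A'\in\mathfrak M$. Then
$$R:=A_1-M_1^{1/2}K=(A_1-A')+\eta(M_1+\eta)^{-1}A'.$$
By injectivity, $\|R\|_\tau$ can be made as small as we like.

Let $M^{(n)},K^{(n)},R^{(n)}$ be the translates of $M_1,K,R$ to the time interval $[n-1,n]$. Put $R_n=R^{(n)}\cdots R^{(1)}$ and $R_0=1$. By telescoping,
$$A_T=\sum_{n=1}^TA(T,n)(M^{(n)})^{1/2}K^{(n)}R_{n-1}+R_T .$$
Hence $A(T,-1)=CX$. Here $C$ is the row with entries $\rho A(T,n)(M^{(n)})^{1/2}$ and $1$, and $X$ is the column with entries $\rho^{-1}K^{(n)}R_{n-1}A(0,-1)$ and $R_TA(0,-1)$. With $H_T=\sum_{n=1}^TR_n^*R_n$ and $c=1+\|K\|/\rho$, we have
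$$CC^*=1+\rho^2M_T,\qquad X^*X\le c^2A(0,-1)^*(1+H_T)A(0,-1).$$
Two applications of \eqref{ell} give $\ell(A_{T+1})\le\ell(\rho M_T^{1/2})+\ell(H_T^{1/2})+\ell(cA_1)$.

Finally $H_T=R^*(1+H')R$, where $H'$ is a translate of $H_{T-1}$. By \eqref{ell} and induction, $\ell(H_T^{1/2})\le T\ell(R)\le T\|R\|_\tau^2/2$. Divide by $T$ and use Proposition~\ref{Pspec}.
\end{proof}

We also need a Szeg\H o limit (compare \cite{LSa}). Let $0\le X\in L^1(\tau)\cap L^2(\tau)$, and let $P=\sum_{x\in G}1_x$ for a box $G\subset\Z^d$. Then
\begin{equation}\label{szego}
\lim_G|G|^{-1}\E\tr\log(1+PXP)=\tau\log(1+X).
\end{equation}
Indeed, put $Y=PX(1-P)$. On the range of $P$ the resolvent identity gives
$$P(t+X)^{-1}P-(t+PXP)^{-1}=(t+PXP)^{-1}Y(t+X)^{-1}Y^*(t+PXP)^{-1}.$$
Integrating over $t\ge1$ shows that $0\le\tr\log(1+PXP)-\tr P\log(1+X)P\le\frac12\|Y\|_\HS^2$. Moreover $\E\|Y\|_\HS^2=o(|G|)$, because $X\in L^2(\tau)$.

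\section{Entropy Estimates}\label{entropy}

Let $X$ be a square integrable random vector in a separable Hilbert space. Let $Z$ be a standard cylindrical Gaussian vector, independent of $X$ and $\GG$. Define the conditional mutual information
$$J(X\mid\GG)=I(X;X+Z\mid\GG).$$
We use the following standard properties \cite{Pi,GSV}.
\begin{itemize}
\item[(J1)] $J(X\mid\GG)=J(X)-I(X+Z;\GG)$. So $J$ decreases as $\GG$ grows, and is continuous along increasing sequences of $\sigma$-fields. It is unchanged if we add to $X$ a $\GG$-measurable vector, or add to $\GG$ a variable conditionally independent of $X$.
\item[(J2)] $J((X,X')\mid\GG)=J(X\mid\GG)+J(X'\mid\GG,X+Z)$. Also $J((X,X)\mid\GG)=J(\sqrt2X\mid\GG)$.
\item[(J3)] $J(X\mid\GG)\le\frac12\E|X-\E(X\mid\GG)|^2$, and $J(X\mid\GG)\le H(X\mid\GG)$ if $X$ is discrete given $\GG$. By splitting $Z$ into two independent halves, $J(X+X'\mid\GG)\le J(\sqrt2X\mid\GG)+\E|X'|^2$.
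\item[(J4)] If $X$ is conditionally Gaussian with covariance $C$, then $J(X\mid\GG)=\frac12\E\tr\log(1+C)$.
\end{itemize}
We regard $u_F$ as an element of $L^2(Q)^F$. For $G\subset\Z^d$, we write $f|_G$ for the restriction of $f$ to $\bigcup_{x\in G}Q_x$.

Let $Z'_n,Z''_n$, $n\in\Z$, be independent white noises on $\R^d$. Define the observations
$$Y'_n=u_n+\sqrt2\,\eps Z'_n,\qquad Y''_n=u_n+\sqrt2\,\eps Z''_n,\qquad Y_n=\tfrac12(Y_n'+Y_n'').$$
Thus $Y$ has noise level $\eps$. The difference $Y'-Y''$ is independent of $(u,z,Y)$, so conditioning on $Y$ has the same effect as conditioning on $(Y',Y'')$.

\begin{Lemma}\label{Lcopy}
If $Y_0'$ is $\GG$-measurable and $\eps\le1$, a copy over $\GG$ satisfies $\|u_0-v_0\|_m\le C_m\eps^{4/7}$.
\end{Lemma}

\begin{proof}
Let $\hat u$ be the convolution of $Y'_0$ with an even mollifier of width $a=\eps^{2/7}$. By Proposition~\ref{Preg}, $\|u_0-\hat u\|_m\le C(a^2+\eps a^{-d/2})\le C\eps^{4/7}$. The pairs $(u_0,\hat u)$ and $(v_0,\hat u)$ have the same law.
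\end{proof}

\begin{Lemma}\label{Lfano}
Let $k\ge1$, and let $F_k$ be the part of $F$ with times in $k\Z$. Then
$$h_\mu\le\liminf_{\eps\to0}\liminf_F|F|^{-1}J(u_{F_k}/\eps\mid z).$$
\end{Lemma}

\begin{proof}
We have $H(\Sigma^F\mid z)\le J(u_{F_k}/\eps\mid z)+H(\Sigma^F\mid Y_{F_k},z)$. By subadditivity and martingale convergence, the last term is at most
$$|F|\max_{0\le n<k}H(\Sigma^{\{(n,0)\}}\mid Y_0,z)+o(|F|).$$
Now $u_n$ is a function of $(u_0,z)$, and each coordinate of $Y_0$ tends to that of $u_0$ as $\eps\to0$. Approximating by functions of finitely many coordinates and using Fano's inequality, we see that the maximum tends to $0$.
\end{proof}

\head{Proof of Theorem A} Fix $k$ and a box $G\subset\Z^d$, and tile a large spatial box by translates of $G$. Apply (J2) first in time and then to the tiles. By (J1),
\begin{equation}\label{chain}
\liminf_F\frac{J(u_{F_k}/\eps\mid z)}{|F|}\le\frac1{k|G|}J(u_k|_G/\eps\mid z,Y_0).
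\end{equation}
Let $v$ be a copy over $(z,Y_0')$, and let $A$ be the propagator along $v$. By (J1), we may replace the conditioning on the right by $(z,Y_0',Y_0'',v)$. Lemmas~\ref{Llin} and~\ref{Lcopy} give
$$u_k=\bigl[v_k+A_k(Y_0''-v_0)\bigr]-\sqrt2\,\eps A_kZ_0''+\mathsf e,\qquad\|\mathsf e\|_2\le C\eps^{8/7}.$$
The bracket is measurable with respect to the conditioning, and $Z_0''$ is independent of $v$. By (J1), (J3) and (J4),
$$J(u_k|_G/\eps\mid z,Y_0)\le\tfrac12\E\tr\log(1+4PA_kA_k^*P)+C|G|\eps^{2/7}.$$
Let $G$ grow and then $\eps\to0$. Since $v$ has the law of $u$, Lemma~\ref{Lfano}, \eqref{chain} and \eqref{szego} give $h_\mu\le\ell(2A_k)/k$. By Proposition~\ref{Pspec} the right side tends to $\Lambda_\mu$. \qed

\medskip
Now let the forcing be Gaussian and $\mu$ Markov. Let $z'$ have the law of $z$ and be independent of $(u,z)$. For $0<\delta<1$ put
$$z^\delta=\sqrt{1-\delta^2}\,z+\delta z',\qquad\tilde z=\delta z-\sqrt{1-\delta^2}\,z'.$$
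These fields are independent, each has the law of $z$, and $z=\sqrt{1-\delta^2}\,z^\delta+\delta\tilde z$. Hence a copy over any $\sigma$-field containing $z^\delta$ satisfies
\begin{equation}\label{zeta}
\|z_t-z_t^v\|_m\le C_m\delta .
\end{equation}
Define the information rate
$$I(\eps,\delta)=\lim_F|F|^{-1}J(u_F/\eps\mid z^\delta).$$
By (J1) and (J2) it is also the infimum over $F$. Theorem B follows from three lemmas.

\begin{Lemma}\label{La}
For every $\eps>0$, $\ \limsup_{\delta\to0}I(\eps,\delta)\le h_\mu$.
\end{Lemma}

\begin{proof}
Given $\eta>0$, choose $\Sigma$ so that $u_0|_Q$ is within mean square distance $\eta\eps^2$ of a function of $\Sigma^{\{(0,0)\}}$. By (J3), $I(\eps,\delta)\le|F|^{-1}H(\Sigma^F\mid z^\delta)+\eta$ for every $F$.

Let $p_i(z)$ be the conditional probabilities of the values of $\Sigma^F$ given $z$. Given $z^\delta$ they are $(U_\delta p_i)(z^\delta)$, where $U_\delta$ is Mehler's operator. Since $U_\delta p_i\to p_i$ in $L^2$, we get $H(\Sigma^F\mid z^\delta)\to H(\Sigma^F\mid z)$. Now let $F$ grow and $\eta\to0$.
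\end{proof}

\begin{Lemma}\label{Lb}
There is a function $\Psi$, with $\Psi(a)\to0$ as $a\to0$, such that for all $\eps,\rho\in(0,1)$, $n\ge1$ and $\delta=\rho\eps2^{-n/2}$,
$$I(\delta/\rho,\delta)\le I(\eps,\delta)+\Psi(\eps)+\Psi(\rho).$$
\end{Lemma}

The uniformity in $n$ is the central point. The proof is in Section~\ref{pscale}.

\begin{Lemma}\label{Lc}
For all $\rho>0$ and integers $T\ge1$, $\ \liminf_{\delta\to0}I(\delta/\rho,\delta)\ge T^{-1}\ell(\rho M_T^{1/2}/\sqrt2)$.
\end{Lemma}

\begin{proof}
Put $\eps=\delta/\rho$, and let $\GG$ be generated by $z^\delta$ and $(u_s,z_s)_{s\le0}$. Keep only the times in $T\Z$ and apply (J2) in time. In each term, enlarge the conditioning to the corresponding translate of $\GG$ and the earlier observation noises. By (J1),
$$I(\eps,\delta)\ge T^{-1}\limsup_G|G|^{-1}J(u_T|_G/\eps\mid\GG).$$
Take a copy over $\GG$, and let $\GG'$ be generated by $\GG$ and $(v,z^v)$. Let $\tilde W$ be the Wiener process driving $\tilde z$. Because $\mu$ is Markov, the increments of $\tilde W$ after time $0$ are independent of $\GG$, and hence of $\GG'$.

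In Lemma~\ref{Llin} we have $r_0=\zeta_0=0$, and we may take $\eta=\delta$ by \eqref{zeta}. Up to a $\GG'$-measurable term, $\zeta_t$ equals $\delta\int_0^te^{(t-s)(\LL-2)}d\tilde W_s$. The stochastic Fubini theorem and Duhamel's formula therefore give
$$u_T=(\GG'\text{-measurable term})+\delta\,\Xi+\mathsf e,\qquad\Xi=\int_0^TA(T,s)\,d\tilde W_s,\qquad\|\mathsf e\|_2\le C\delta^2 .$$
Here $A$ is taken along $v$. Given $\GG'$, the field $\Xi$ is Gaussian with covariance $M_T$. By (J1) and (J3),
$$J(u_T|_G/\eps\mid\GG)\ge J(\rho\,\Xi|_G/\sqrt2\mid\GG')-C|G|\rho^2\delta^2 .$$
We conclude with (J4) and \eqref{szego}.
\end{proof}

\head{Proof of Theorem B} By Lemma~\ref{Linj}, Proposition~\ref{Pcontrol} and Lemma~\ref{Lc}, we have $\liminf_{\delta\to0}I(\delta/\rho,\delta)\ge\Lambda_\mu$ for every $\rho>0$. Let $n\to\infty$ in Lemma~\ref{Lb} and use Lemma~\ref{La}. This gives
$$\Lambda_\mu\le h_\mu+\Psi(\eps)+\Psi(\rho).$$
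Letting $\eps,\rho\to0$ gives $\Lambda_\mu\le h_\mu$. Theorem A is the opposite inequality. \qed

\begin{Proposition}\label{Pvar}
Under {\rm(H1)}, $\htop=\sup_\mu h_\mu$.
\end{Proposition}

This is proved in Section~\ref{pvar}. Together with Theorem A and Proposition~\ref{Pcd}, it gives Theorem C.

\section{Proof of Lemma~\ref{Lprop}}\label{pprop}

Write $y\sim x$ if $|y-x|_\infty\le1$. Let $\chi_x$ be the translates of a smooth cutoff, with $\chi_x=1$ on $Q_x$ and support in $\bigcup_{y\sim x}Q_y$. For a solution $\psi$ put $a_x=\int\chi_x^2|\psi|^2$. Integration by parts gives
$$\dot a_x\le-\tfrac12\int|\nabla(\chi_x\psi)|^2+C\sum_{y\sim x}a_y-2\int\chi_x^2\ip{V\psi,\psi}.$$
Under (H1) the last term is non-positive, and we set $m_x=0$. Under (H2) we set $m_x=\int_{\operatorname{supp}\chi_x}(|u|^{2q+2}+|v|^{2q+2})$ and $\vartheta=dq/(2q+2)$. The H\"older and Gagliardo--Nirenberg inequalities give
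$$\int|V||\chi_x\psi|^2\le Cm_x^{q/(q+1)}\Bigl(\int|\nabla(\chi_x\psi)|^2\Bigr)^{\vartheta}a_x^{1-\vartheta}\le\tfrac14\int|\nabla(\chi_x\psi)|^2+C(1+m_x)a_x .$$
The second step uses $q/(q+1)\le1-\vartheta$, which is the condition $dq\le2$.

In both cases $\dot a_x\le Cm_xa_x+C\sum_{y\sim x}a_y$. Iterating the integrated inequality gives
\begin{equation}\label{paths}
a_x(t)\le\sum_{n\ge0}\frac{(CT)^n}{n!}\sum_\gamma E_\gamma\,a_{\gamma_n}(s),\qquad E_\gamma=\exp\Bigl(C\sum_{y\in\gamma}\int_0^Tm_y\Bigr).
\end{equation}
Here $\gamma$ runs over the $3^{dn}$ paths $x=\gamma_0\sim\dots\sim\gamma_n$, and each visited site is counted once in $E_\gamma$. We show below that
\begin{equation}\label{expm}
\E E_\gamma^m\le e^{C_m(n+1)}\qquad\text{for all }m .
\end{equation}
Granting this, the variable
$$\Gamma_x^2=\sum_n\frac{(CT)^n}{n!}e^{2\sqrt d(n+1)}\sum_\gamma E_\gamma$$
is moderate. Its finiteness shows that the remainder in the iteration tends to $0$ for solutions of polynomial growth. If $\psi_s$ is supported in $Q_y$, only paths with $\sqrt d(n+1)\ge|x-y|$ contribute to \eqref{paths}. This proves the stated bound and uniqueness. Existence follows by truncating $V$, since the estimates are uniform in the truncation.

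It remains to prove \eqref{expm} under (H2). For a finite set $U\subset\Z^d$ put $\phi=\sum_{y\in U}e^{-\ip{\cdot-y}}$. Then $\phi\le C$, $|\nabla\phi|\le\phi$ and $\int\phi\le C|U|$. Let $X=\int\phi|u|^2$ and $D=\int\phi|u|^{2q+2}$. By It\^o's formula,
$$dX\le(CX+C|U|-2D)\,dt+d\mathcal M,\qquad d\ip{\mathcal M}\le CX\,dt,$$
where $\mathcal M$ is a local martingale. The second bound holds because $\sigma$ is bounded on $L^2$.

Multiply by $\theta=(t+1)^3$ and integrate over $[-1,T]$; this removes the initial value. Since $q\ge\frac12$, Young's inequality gives $K(t+1)^2X\le\theta D+C_K|U|$ on this interval, for every $K$. Therefore, for every $\eta>0$,
$$\eta\int_{-1}^T\theta D\,dt\le C_\eta|U|+\eta\int_{-1}^T\theta\,d\mathcal M-\frac{\eta^2}2\int_{-1}^T\theta^2\,d\ip{\mathcal M}.$$
The exponential supermartingale gives $\E\exp(\eta\int_0^TD\,dt)\le e^{C_\eta|U|}$. The same bound holds for $v$, which has the same law. Take for $U$ the set of sites of $\gamma$. The Cauchy--Schwarz inequality yields \eqref{expm}. \qed

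\section{Proof of Lemma~\ref{Linj}}\label{pinj}

We adapt the quadratic variation argument of Mattingly and Pardoux \cite{MP}. Let $\Pi\in\mathfrak M$ be the projection onto the kernel of $M_1$. Then
$$\int_0^1\|\sigma^*A(1,s)^*\Pi\|_\tau^2\,ds=\tau(\Pi M_1)=0.$$
Let $\psi=\Pi f_0$, with $f_0$ in a countable dense set of compactly supported functions, and put $\psi_s=A(1,s)^*\psi$. Almost surely $\sigma^*\psi_s=0$ for almost every $s\in[0,1]$, and then for every $s$ by continuity. We must show that $\psi=0$.

By Lemma~\ref{Lprop}, $|\psi_s|_x$ grows at most polynomially, uniformly in $s$. For $f$ rapidly decreasing together with two derivatives,
\begin{equation}\label{adj}
\frac d{ds}\ip{\psi_s,f}=-\ip{\psi_s,\LL f-DN(u_s)f}.
\end{equation}
For open $O\subset\R^d$, let $\mathcal S_O$ be the space of $f$ with $\hat f\in C_c^\infty(O)$. Call $O$ a \emph{gap} if $\psi_s\perp\mathcal S_O$ for all $s\in[0,1]$. Unions of gaps are gaps, and the open set $K=\{\hat\sigma\ne0\}$ is a gap. If $\hat\sigma$ has no zeros, we are done.

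Let $q$ be an integer and $K\neq\emptyset$. We show that if $O$ is a gap, so is $O+K-K$. Since $K-K$ is a neighbourhood of $0$, it will follow that $\R^d$ is a gap.

\head{Differentiating along the noise} Let $p(a)$ be a polynomial in $a,\bar a$ whose coefficients are Schwartz functions of $x$. We claim that
\begin{equation}\label{rough}
\ip{\psi_s,p(u_s)}=0\ \text{ for all }s\quad\Longrightarrow\quad\ip{\psi_s,Dp(u_s)g}=0\ \text{ for all }s\text{ and all }g\in\mathcal S_K .
\end{equation}
Write $\Delta W=W_{s+h}-W_s$. Up to polynomial weights in $x$, we have $\Delta W=O(h^{1/3})$ in $C^2$, and $u_{s+h}-u_s=\Delta W+O(h)$ in the supremum norm. Hence
$$p(u_{s+h})=p(u_s)+Dp(u_s)\Delta W+O(h^{2/3}),$$
with a rapidly decreasing remainder. By \eqref{adj}, $\ip{\psi_{s+h}-\psi_s,\,p(u_s)+Dp(u_s)\Delta W}=O(h)$. Put $\xi_s=Dp(u_s)^*\psi_s$. The hypothesis of \eqref{rough} then gives $\ip{\xi_s,\Delta W}=O(h^{2/3})$, uniformly in $s$. So $\sum\ip{\xi_s,\Delta W}^2\to0$ along the dyadic partitions of $[0,1]$.

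On the other hand, $W$ is a Wiener process in $H=L^2(\ip x^{-d-1}dx)$. Almost surely these sums converge to $\int_0^1\|\sigma^*\xi_s\|_{L^2}^2ds$, simultaneously for all continuous paths $\xi$ in the dual space $H^*$, adapted or not. Indeed, this holds for a countable dense family of dyadic step functions, and $\sum\|\Delta W\|_H^2$ stays bounded. Our $\xi$ is such a path. So $\sigma^*\xi_s=0$, which proves \eqref{rough}.

\head{Enlarging a gap} Let $O$ be a gap and $f\in\mathcal S_O$. Then $\LL f\in\mathcal S_O$, so \eqref{adj} gives $\ip{\psi_s,DN(u_s)f}=0$. Applying \eqref{rough} $2q$ times, we get
$$\ip{\psi_s,D^{2q+1}N(f,g_1,\dots,g_{2q})}=0\qquad\text{for all }g_j\in\mathcal S_K .$$
The derivative here is a non-zero constant times the sum of the products of its arguments in which exactly $q$ factors are conjugated. Multiply the arguments by independent phases. The products and their conjugates then carry distinct characters, so each contribution vanishes separately:
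$$\int\overline{\psi_s}\,f\,g_1\cdots g_q\,\overline{g_{q+1}\cdots g_{2q}}\,dx=0 .$$
Let $k,k'\in K$. Let $g_1\to e^{ik\cdot x}$ and $g_j\to e^{ik'\cdot x}$ for $j\ge2$, boundedly and pointwise. We obtain $\ip{\psi_s,e^{i(k-k')\cdot x}f}=0$. Thus $O+k-k'$ is a gap. \qed

\section{Proof of Lemma~\ref{Lb}}\label{pscale}

Let $\operatorname{mse}(\eps,\delta)=\|u_0-\E(u_0\mid z^\delta,Y)\|_2^2$, where $Y=(Y_n)_{n\in\Z}$. By (J2) and (J3),
$$J(\sqrt2X\mid\GG)-J(X\mid\GG)\le\tfrac12\E|X-\E(X\mid\GG,X+Z)|^2.$$
This is a one-step form of the identity of \cite{GSV}. Take $X=u_F/\eps$ and let $F$ grow. Martingale convergence gives
\begin{equation}\label{step}
I(\eps/\sqrt2,\delta)-I(\eps,\delta)\le\operatorname{mse}(\eps,\delta)/(2\eps^2).
\end{equation}
We bound the right side, for $\delta\le\eps\le1$, by constructing an estimator of $u$.

\head{The space-time operator} Take a copy over $(z^\delta,Y')$. Put $r=u-v$, and let $A$ be the propagator along $v$. Define $(\mathcal Af)_n=A(n,n-1)f_{n-1}$, a matrix indexed by the cells $c\in\Z^{1+d}$. Let $\mathcal H$ be the Hilbert space of covariant random sequences $f=(f_n)$, with norm $\|f\|=\|f_0\|_2$. Lemma~\ref{Llin}, Lemma~\ref{Lcopy} and \eqref{zeta} give
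\begin{equation}\label{resid}
\|r-\mathcal Ar\|\le C(\delta+\eps^{8/7})=C\eps\varrho,\qquad\varrho:=\delta/\eps+\eps^{1/7}\le2 .
\end{equation}
The operator $\mathcal A$ may be unbounded, so we normalise it. Let $B$ be block diagonal, with
$$B_c=\Bigl(1+\sum_{c'}e^{|c-c'|/4}\mathcal A_{cc'}\mathcal A_{cc'}^*\Bigr)^{1/2},$$
and put
$$D=B^{-1}(1-\mathcal A),\qquad S=1-D .$$
By \eqref{HS}, $\E\tr(B_c^2-1)<\infty$, and hence $\sum_c\E\|S_{0c}\|_\HS^2<\infty$. Also $\|B_c^{-1}\mathcal A_{cc'}\|\le e^{-|c-c'|/8}$. So $D$ and $S$ are bounded, with deterministic bounds, both on $\mathcal H$ and on $\ell^2(\Z;L^2(\R^d))$. On both spaces their adjoints are the transposed matrices. Since $B\ge1$, \eqref{resid} gives $\|Dr\|\le C\eps\varrho$.

\head{The estimator} On $\mathcal H$ let $P=\varrho(D^*D+\varrho)^{-1}$, and put $\hat u=v+PS(Y''-v)$. As $P$ is a limit of polynomials in $D^*D$, the field $\hat u$ is a function of $(v,Y'')$. Given $(z^\delta,Y',Y'')$, the copy $v$ is independent of $u$. Hence $\operatorname{mse}(\eps,\delta)\le\|u-\hat u\|^2$. Now
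$$u-\hat u=(D^*D+\varrho)^{-1}D^*Dr+PDr-\sqrt2\,\eps PSZ''.$$
We have $\|(D^*D+\varrho)^{-1}D^*\|\le\varrho^{-1/2}$ and $\|P\|\le1$. Let $\mathfrak m$ be the spectral measure of $D^*D$ at the vector $SZ''\in\mathcal H$. Then
\begin{equation}\label{mse}
\operatorname{mse}(\eps,\delta)\le C\eps^2\kappa(\varrho),\qquad\kappa(\varrho)=\varrho+\int\frac{\varrho}{t+\varrho}\,\mathfrak m(dt).
\end{equation}
The noise $Z''$ is independent of $v$, and $v$ has the law of $u$. So the finite measure $\mathfrak m$ does not depend on $\eps$ or $\delta$. More precisely, let $\tau'$ be the trace per unit space-time volume. Then
\begin{equation}\label{mtrace}
\int f\,d\mathfrak m=\tau'\bigl(f(D^*D)SS^*\bigr)\le\|S\|^2\,\tau'f(D^*D)
\end{equation}
for continuous $f\ge0$. The identity is a Gaussian computation when $f$ is a polynomial, and extends by uniform approximation.

\head{The determinant bound} Let $\varphi(t)=t-1-\log t\ge0$. We show that
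\begin{equation}\label{det}
\tau'\varphi(D^*D)<\infty .
\end{equation}
This plays the part of the log-H\"older continuity of the density of states of Craig and Simon \cite{CS}.

Let $\Pi$ be the projection onto finitely many eigenvectors of the operators $B_c$, $c\in F$. On its range, $D_\Pi=\Pi D\Pi=B^{-1}(1-\Pi\mathcal A\Pi)$. The operator $\Pi\mathcal A\Pi$ is strictly triangular in time. Therefore $\det D_\Pi=\det(B^{-1}|_{\operatorname{ran}\Pi})$ and $\|D_\Pi\|_\HS^2\le\operatorname{rank}\Pi+\|\Pi\mathcal A\|_\HS^2$. It follows that
$$\tr\varphi(D_\Pi^*D_\Pi)=\|D_\Pi\|_\HS^2-\operatorname{rank}\Pi-2\log\det D_\Pi\le\sum_{c\in F}\bigl(\|1_c\mathcal A\|_\HS^2+\tr(B_c^2-1)\bigr).$$
Let $D_F$ be the compression of $D$ to the cells of $F$, extended by the identity. Letting $\Pi$ increase, Fatou's lemma gives $\E\tr\varphi(D_F^*D_F)\le C|F|$.

So some cell $c$ in the central half of $F$ satisfies $\E\tr(1_c\varphi(D_F^*D_F)1_c)\le C'$, with $C'$ independent of $F$. Translate that cell to the origin and let $F$ grow. Then $D_F^*D_F\to D^*D$ strongly. The function $\varphi$ is an increasing limit of bounded continuous non-negative functions, so Fatou's lemma gives \eqref{det}.

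\head{Summing over scales} By \eqref{mtrace} and \eqref{det},
$$\int_0^1\kappa(\varrho)\frac{d\varrho}\varrho=1+\int\log(1+1/t)\,\mathfrak m(dt)<\infty .$$
The function $\kappa$ is increasing and subadditive. Hence $\Psi(a)=C\sum_{j\ge0}\kappa(a^{1/7}2^{-j/14})$ is finite, and tends to $0$ with $a$.

Now let $\eps,\rho,n,\delta$ be as in the lemma, and put $\eps_j=2^{-j/2}\eps$. Then $\eps_n=\delta/\rho$ and $\delta/\eps_j=\rho2^{-(n-j)/2}$. Summing \eqref{step} and \eqref{mse} over $0\le j<n$ gives
$$I(\delta/\rho,\delta)-I(\eps,\delta)\le C\sum_{j<n}\bigl(\kappa(\eps_j^{1/7})+\kappa(\rho2^{-(n-j)/2})\bigr)\le\Psi(\eps)+\Psi(\rho).\eqno\qed$$

\section{Proof of Proposition~\ref{Pvar}}\label{pvar}

By Proposition~\ref{Preg} and \eqref{weq}, $\KK_z$ is almost surely compact for locally uniform convergence. Its graph is Borel. So we can choose, measurably in $z$, a maximal subset $E_z\subset\KK_z$ whose points satisfy $\|u_F-v_F\|_\infty>\eta$. Then
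$$\mathcal N_z(F,2\eta)\le|E_z|\le\mathcal N_z(F,\eta).$$
Let $\mu$ be invariant. Approximating $u$ by a point of $E_z$ and using (J3), we get
$$J(u_F/\eps\mid z)\le\E\log\mathcal N_z(F,\eta)+|F|\eta^2/\eps^2.$$
Let $F$ grow and $\eta\to0$. Lemma~\ref{Lfano} with $k=1$ gives $h_\mu\le\htop$.

For the converse we follow Misiurewicz \cite{Mi}. Fix $\eta$ and take $F=[0,n)^{1+d}$. Let $\pi_n$ be the law of $(u,z)$ when $u$ is uniform on $E_z$, and let $\mu_n$ be the average of its translates over $F$. By Proposition~\ref{Preg} the $\mu_n$ are tight. A limit point $\mu$ is stationary and carried by solutions of \eqref{weq}. These have polynomial growth, because the moment bounds pass to the limit. So $\mu$ is an invariant measure.

Fix $M$. Choose a finite partition $\Sigma$ of $C(Q)$ with $\mu$-null boundaries, such that the ball $\{\|f\|_{C^2(Q)}\le M\}$ is covered by elements of diameter at most $\eta$. The ball of radius $R$ can be covered by $\exp(C_\eta(1+R)^d)$ sets of diameter at most $\eta$. Let $R_c$ be the translates of the variable $R$ of Proposition~\ref{Preg}. Given $z$ and $\Sigma^F$, the number of possible points of $E_z$ is therefore at most $\exp\sum_{c\in F}C_\eta(1+R_c)^d1_{\{R_c>M\}}$. Thus
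$$\E\log|E_z|\le H_{\pi_n}(\Sigma^F\mid z)+|F|\,C_\eta\E\bigl[(1+R)^d;R>M\bigr].$$
For a fixed box $F'$, subadditivity and concavity of conditional entropy give
$$|F|^{-1}H_{\pi_n}(\Sigma^F\mid z)\le|F'|^{-1}H_{\mu_n}(\Sigma^{F'}\mid z)+o(1).$$
The law of $z$ is fixed, and $H(\Sigma^{F'}\mid z)$ is the infimum of the entropies conditional on finite partitions of the $z$-space with null boundaries. Hence $\limsup H_{\mu_n}(\Sigma^{F'}\mid z)\le H_\mu(\Sigma^{F'}\mid z)$ along the convergent subsequence. Letting $F'$ grow and then $M\to\infty$, we obtain
$$\lim_F|F|^{-1}\E\log\mathcal N_z(F,2\eta)\le h_\mu .$$
Since $\eta$ is arbitrary, $\htop\le\sup_\mu h_\mu$. \qed

\end{document}
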